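# The Computational Complexity of the Mountain Pass Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** If two low points of a smooth function are separated by a high barrier, then the function has approximate stationary points at about the height of the barrier or above. This is the mountain pass theorem. We determine the complexity of finding such a point. The answer is the class of total search problems associated with Frege proofs, which we denote by FREGE and which contains PLS, PPA and PPP. We prove the following.

1. The mountain pass problem is FREGE-complete. It is hard in dimension 7, with a hyperplane as the barrier, even if every approximate stationary point is accepted.
2. Finding approximate stationary points of $\min_{x\in\mathbb R^d}\max_{y\in[0,1]}f(x,y)$, for smooth $f\ge0$, is FREGE-complete for every $d\ge6$.
3. Neither problem has a black-box reduction to a problem in PLS, PPA or PPP. In this sense, min-max optimization with an unconstrained minimizer is strictly harder than both unconstrained minimization and min-max optimization over a box.

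## 1 Introduction

Many existence proofs in nonlinear analysis start from a smooth function $f:\mathbb R^d\to\mathbb R$ and a set $\Omega$ such that

$$0\in\Omega,\qquad e_1\notin\Omega,\qquad f(0),f(e_1)\le0,\qquad f\ge1\text{ on }\partial\Omega. \tag{1}$$

The mountain pass theorem of Ambrosetti and Rabinowitz [1973], in the form without a compactness assumption [Brezis and Nirenberg, 1983], then gives for each $\varepsilon>0$ a point $x$ with

$$\|\nabla f(x)\|\le\varepsilon\qquad\text{and}\qquad f(x)\ge1-\varepsilon. \tag{2}$$

Such points model transition states in physics and chemistry, and many numerical methods search for them [E et al., 2002; Moré and Munson, 2004]. Since Papadimitriou [1994], existence theorems such as those of Brouwer and Borsuk–Ulam have been classified by the complexity of finding the object they promise. We know of no such classification for the mountain pass theorem.

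**Question 1:** *How hard is it to find a point satisfying (2)?*

The same geometry appears in the nonconvex-nonconcave problem

$$\min_{x\in\mathbb R^d}\ \max_{y\in[0,1]}f(x,y),\qquad f\ge0. \tag{3}$$

The complexity of finding first-order solutions is known for its closest relatives.

- Fearnley et al. [2022]: minimization over a box is complete for CLS = PPAD ∩ PLS.
- Hollender and Zampetakis [2023]: minimization over $\mathbb R^d$ is PLS-complete.
- Bernasconi and Castiglioni [2026]: min-max optimization over a box, which lies in PPAD [Daskalakis et al., 2021], is PPAD-hard. This holds even for quadratics [Bernasconi et al., 2026]. With two variables the problem is CLS-hard [Kalavasis et al., 2026].

For minimization, removing the box takes away the fixed-point argument and leaves the potential argument. In (3), neither is available.

**Question 2:** *How hard is it to find an approximate stationary point of (3)?*

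To answer these questions we have to look above the standard classes. Goldberg and Papadimitriou [2018] defined a class containing PLS, PPA and PPP. Thapen [2024] proposed for the same role a plausibly smaller class, the one we call FREGE. Its known complete problems come from logic: local improvement principles [Kołodziejczyk et al., 2011], finding an error in an exponentially long Frege proof of a contradiction [Beckmann and Buss, 2017], and Thapen's games.

**Question 3:** *Is some classical problem of analysis or optimization complete for a class that contains PLS, PPA and PPP?*

### 1.1 Our Results

We answer all three questions.

1. **Mountain passes (Theorem 3.1).** Finding a point satisfying (2) is FREGE-complete for every $d\ge7$.
2. **Min-max optimization (Theorem 3.2).** Finding an approximate stationary point of (3) is FREGE-complete for every $d\ge6$.

These results have two consequences.

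(a) **Simultaneous hardness.** Both problems are hard for PLS, PPA and PPP. So neither lies in one of these classes unless that class contains the other two. To our knowledge, no problem of continuous optimization was known to be hard for all three.

(b) **Bounded vs unbounded domains (Corollary 1).** Min-max optimization over a box reduces to (3), and there is no black-box reduction in the other direction.

The accuracy is written in binary and is exponentially small in our hard instances. As in the usual formulation of Brouwer's problem, $f$ is given by a program.

Our starting point is the main idea of Hollender and Zampetakis [2023]. They make the objective periodic, which removes the boundary that a fixed-point argument would need. Periodicity forces a minimum and a maximum, and they hide these in two copies of a hard instance, one in a valley and one on a ridge. We apply this idea to saddle points. Their copies are networks of paths and encode local search. Ours are two-dimensional complexes, and we show that these can encode every problem in FREGE.

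### 1.2 Open Questions

1. What is the smallest dimension in which our theorems hold?
2. Our hardness result extends to several maximizing variables by adding unused ones. Does membership in FREGE extend as well?
3. Do the problems remain FREGE-hard for explicit polynomials in many variables?

## 2 Preliminaries

**Notation.** The norm $\|\cdot\|$ is Euclidean, and $e_i$ is the $i$th standard basis vector. Tuples are ordered lexicographically. Reductions are polynomial-time and many-one.

**Input model.** The functions $f$ and $\nabla f$ are given by clocked polynomial-time Turing machines that return exact rational values at rational points. The set $\Omega$ is given by a machine that decides membership. We expect $f$ to be $L$-Lipschitz and $L$-smooth, so that for all $u,v$,

$$\begin{gathered}|f(u)-f(v)|\le L\|u-v\|,\qquad \|\nabla f(u)-\nabla f(v)\|\le L\|u-v\|,\\ |f(v)-f(u)-\langle\nabla f(u),v-u\rangle|\le\tfrac L2\|u-v\|^2 .\end{gathered}\tag{4}$$

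### 2.1 Total Search Problems and the Class FREGE

A *formula* is a Boolean circuit preceded by quantifiers that bind its input gates. We write $\psi|_b$ for the result of hard-wiring the bit $b$ into the free input of $\psi$, without simplification. The map $A$ that gives each formula its truth value obeys the rules

$$\begin{gathered}A(\varphi)=\text{the value of }\varphi\quad\text{if }\varphi\text{ has no quantifiers},\\ A(\exists x\,\psi)=A(\psi|_0)\vee A(\psi|_1),\qquad A(\forall x\,\psi)=A(\psi|_0)\wedge A(\psi|_1).\end{gathered}\tag{5}$$

**Definition 2.1** (Thapen [2024]). A problem in TFNP belongs to FREGE if some polynomial-time oracle algorithm has the following property. For every input and *every* oracle $A$, truthful or not, it outputs either a solution or an instance of (5) violated by the answers it received.

We use the following known facts.

**Theorem 2.1** (Thapen [2024]; Beckmann and Buss [2017]). *FREGE is closed under reductions, and the Frege consistency search problem is complete for it. It contains PLS, PPA and PPP. It also contains every NP search problem whose totality is provable in the bounded arithmetic theory $U^1_2$.*

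Here are the two problems that we classify. Each input includes rationals $\varepsilon\in(0,1)$ and $L\ge1$.

> **Definition 2.2.** MOUNTAIN-PASS
>
> **Input:** $f:\mathbb R^d\to\mathbb R$, $\nabla f$ and $\Omega$, with $0\in\Omega$, $e_1\notin\Omega$ and $f(0),f(e_1)\le0$.
>
> **Goal:** Find $x$ satisfying (2).
>
> **Violations:** A pair violating (4), or a pair $u,v$ with exactly one point in $\Omega$ and $f(u)+L\|u-v\|<1$.

> **Definition 2.3.** MIN-MAX
>
> **Input:** $f:\mathbb R^d\times[0,1]\to\mathbb R$ and $\nabla f$.
>
> **Goal:** Find $(x,y)$ at which $\|\nabla_xf\|\le\varepsilon$, $\ \partial_yf\le\varepsilon$ unless $y=1$, and $\partial_yf\ge-\varepsilon$ unless $y=0$.
>
> **Violations:** A pair violating (4), or a point where $f<0$.

Violations count as solutions. They cannot occur when the intended hypotheses hold, and our hard instances have none.

All our reductions pass through a combinatorial problem. Its input is a forest with two roots and a purported derivation that the roots are connected.

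> **Definition 2.4.** TWO-SINKS
>
> **Input:** Circuits describing the following objects.
>
> - A map $S$ on the *states* $0,\dots,N$. It fixes the *sinks* $\bot_0=0$ and $\bot_1=1$, and $S(v)<v$ for $v\ge2$.
> - For each *claim* $c\in\{1,\dots,M\}$, a *chain* $v_0,\lambda_1,v_1,\dots,\lambda_k,v_k$ with $k\ge0$. The $v_i$ are states, and each *link* $\lambda_i$ is either the word "step" or a claim smaller than $c$. The *ends* of $c$ are $\{v_0,v_k\}$. Claim $M$ has ends $\{\bot_0,\bot_1\}$.
>
> The link $\lambda_i$ is *sound* if it is a step and $S$ maps one of $v_{i-1},v_i$ to the other, or if it is a claim with ends $\{v_{i-1},v_i\}$.
>
> **Goal:** Find a *broken* claim, that is, one with an unsound link.

The format conditions can be enforced syntactically. We write $u\sim v$ for a claim with ends $\{u,v\}$, and $u\to v$ when $S(u)=v$.

In reductions, states and claims are strings from polynomial-time decidable sets. They carry computable *ranks*, which decrease along steps and from a claim to its links. We number them by the pair (rank, string), with the sinks first and the final claim last. An unused state number steps to $\bot_0$. An unused claim number gets the chain consisting of $\bot_0$ alone.

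## 3 FREGE-Completeness of Mountain Passes and Min-Max Optimization

**Theorem 3.1.** *MOUNTAIN-PASS is FREGE-complete. It is hard for each fixed $d\ge7$, on instances without violations in which $\Omega$ is a half-space, even if the requirement $f(x)\ge1-\varepsilon$ is dropped.*

**Theorem 3.2.** *MIN-MAX is FREGE-complete. It is hard for each fixed $d\ge6$, on instances without violations.*

**Corollary 1.** *Finding approximate stationary points in unconstrained minimization, or in min-max optimization over a box, reduces to each of these two problems. Neither of the two has an efficient black-box reduction to a problem in PLS, PPA or PPP.*

*Proof.* The problems in the first sentence lie in PLS and PPAD respectively, and hence in FREGE. The inclusions PPA, PPP ⊆ FREGE and our hardness reductions remain valid when circuits have oracle gates. A black-box reduction as in the second sentence would therefore give PPA ⊆ PLS, PPP ⊆ PPA or PPA ⊆ PPP in the black-box model. All three are false [Beame et al., 1998; Buresh-Oppenheim and Morioka, 2004]. ∎

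The theorems follow from Lemmas 1–3 below.

### 3.1 Membership in FREGE

Label each point of a fine grid by the side on which a descent from that point ends. Away from stationary points, the descent steps of two neighbors can be joined by a short path lower down. By induction, neighbors have the same label, which is impossible along the whole segment from $0$ to $e_1$. This is the argument of Newman's lemma [1942], and it yields an instance of TWO-SINKS. To keep the instance finite, we use the *valid points* of Hollender and Zampetakis [2023]: a point is kept only if its value is low enough for its distance from the origin.

**Lemma 1.** *TWO-SINKS lies in FREGE, and both MOUNTAIN-PASS and MIN-MAX reduce to it.*

The proof is in Appendix A.

### 3.2 FREGE-hardness

The hardness proof has a logical part and a geometric part. They are carried out in Appendices B and C.

**Lemma 2.** *TWO-SINKS is FREGE-hard.*

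*High-level proof sketch.* View the algorithm of Definition 2.1 as a decision tree. Consider an exponentially long computation that descends the tree, evaluates each query by brute force, and reports whether the leaf it reaches is smaller than $\ell$. The two extreme values of $\ell$ give opposite reports.

We derive that $\ell$ and $\ell+1$ give the same report whenever leaf $\ell$ exhibits a violation of (5). To do so, we evaluate the formulas of that violation in lockstep inside the tree, until the leaf is visibly unreachable. The derivation can therefore break only at a leaf that holds a solution.

**Lemma 3.** *TWO-SINKS reduces to MOUNTAIN-PASS with $d=7$ and to MIN-MAX with $d=6$, with the additional properties stated in Theorems 3.1 and 3.2.*

*High-level proof sketch.* We turn the derivation into a two-dimensional complex and draw a thickened copy $K$ of it in a six-dimensional box. The two sinks correspond to opposite faces of the box. The cells of $K$ cancel in pairs except at broken claims, yet $K$ contains a straight segment $E$ between these faces.

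We then add a periodic seventh variable. Sliding $E$ along it gives a circle of paths across the barrier. This forces two saddle points, whose indices have opposite parity. Following Hollender and Zampetakis, we absorb them in a valley copy and a ridge copy of $K$. Every other cell gets a partner, and interpolation gives a smooth function with no approximate stationary point near a paired cell.

The pairings are discrete Morse functions [Forman, 1998], assembled block by block as in the patchwork theorem [Kozlov, 2008]. The cancellation in the periodic direction resembles Mather's [1965] trick of multiplying a space by a circle. We prove what we need directly.

## Appendix A. Membership in FREGE: Proof of Lemma 1

### A.1 Totality of TWO-SINKS

We prove totality in $U^1_2$ and apply Theorem 2.1. This theory has length induction for statements asserting the existence of a bounded set. For bounded first-order formulas with set parameters, it has comprehension, induction and the least number principle [Buss, 1986].

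We first obtain a table $Z(v,t)$, for $t\le2^j$, such that $Z(v,0)=v$ and $Z(v,t+1)=S(Z(v,t))$. For $j=0$ it exists by comprehension. A table for $j$ extends to a table for $j+1$ by setting $Z(v,2^j+t)=Z(Z(v,2^j),t)$. Length induction gives a table with $2^j>N$.

Induction on $t$ shows that $Z(v,t)\le\max(1,v-t)$ and $Z(S(v),t)=Z(v,t+1)$. Hence $\mathrm{val}(v)=Z(v,N)$ is a sink, $\mathrm{val}(S(v))=\mathrm{val}(v)$, and $\mathrm{val}$ fixes both sinks.

The ends of claim $M$ have different values. Take the least claim with this property. Each of its sound links joins two states of equal value, so it is broken.

### A.2 Reducing the Continuous Problems to TWO-SINKS

Let $n$ be the number of variables. Let $e=e_1$ for MOUNTAIN-PASS, and let $e$ be the unit vector of $y$ for MIN-MAX. Put

$$\kappa=\frac{\varepsilon}{4n},\qquad \gamma=\frac1{\lceil2L/\kappa\rceil},\qquad B=|f(0)|+L+2,\qquad P(u)=f(u)+\kappa\|u\|_\infty .$$

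Then $L\gamma\le\kappa/2\le\varepsilon/8$.

Each assertion below concerns a constant number of points. If it fails, these points include a solution or a violation. In that event we use $\bot_0$ for an undefined state and a single step for an undefined chain. Every broken claim will thus yield a solution, by recomputing its chain.

**States.** Besides the sinks, the states are the points $u\in\gamma\mathbb Z^n$ of the domain with $f(u)\ge-B$ and $P(u)\le B$. They satisfy $\|u\|_\infty\le2B/\kappa$, so they have short descriptions. The rank of $u$ is $\lfloor(P(u)+B)/(\kappa\gamma)\rfloor$. By (4), every grid point of the segment $[0,e]$ is a state.

**Moves.** A *move* is a vector $\pm\gamma e_i$. A move $a$ is *good at $u$* if $\langle\nabla f(u),a\rangle\le-4\kappa\gamma$. If $a$ is good at $u$, $\|w-u\|\le2\gamma$, and $w,w+a$ lie in the domain, then (4) gives

$$f(w+a)\le f(w)-4\kappa\gamma+\tfrac52L\gamma^2\le f(w)-2\kappa\gamma,\qquad P(w+a)\le P(w)-\kappa\gamma. \tag{6}$$

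Moves that are good at neighboring grid points cannot be opposite, since $L\gamma<8\kappa$.

**Steps.** For MOUNTAIN-PASS, the *side* of $u$ is $0$ if $u\in\Omega$ and $1$ otherwise, and $u$ is *settled* if $f(u)<1-\varepsilon$. For MIN-MAX, a point $(x,y)$ is settled if $y\in\{0,1\}$, and its side is then $y$.

A settled state steps to the sink of its side. An unsettled state $u$ that is not a solution has $\|\nabla f(u)\|>\varepsilon$, so it has a good move. Let $a(u)$ be the first one, and put $S(u)=u+a(u)$. This point lies in the domain and has value at least $-1$. By (6) it is a state of smaller rank.

**Claims.** There are three families, each ranked above the previous one.

*(i) For MOUNTAIN-PASS only: $u\sim\bot_{\mathrm{side}(u)}$ whenever $f(u)<1-L\gamma$, ranked by $u$.* If $u$ is settled, one step suffices. Otherwise $S(u)$ has a smaller value, and it has the same side unless $u,S(u)$ is a violation. Use a step and the claim for $S(u)$.

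*(ii) $u\sim v$ for neighboring states, ranked by the larger of their ranks.* Suppose both are unsettled, and let $a=a(u)$ and $b=a(v)$. These moves are equal or orthogonal, and we have the respective chains

$$u\to u+a\sim v+a\leftarrow v,\qquad\quad u\to u+a\sim v+a\sim v+a+b\sim v+b\leftarrow v. \tag{7}$$

The inner points lie in the domain and have value at least $-1$. By (6), each is a state of smaller rank than $u$ or than $v$. So the links in (7) are smaller claims.

Now suppose $u$ is settled. For MOUNTAIN-PASS, both values are below $1-\varepsilon+L\gamma<1-L\gamma$. The two points then have the same side, and we use (i) twice.

For MIN-MAX, let $\bot=S(u)$. If $v$ is also settled, use $u\to\bot\leftarrow v$. Otherwise $v-u$ points inward from the boundary. Let $b=a(v)$.

- If $b$ points outward, then $v\to u$.
- If $b$ is parallel to the boundary, use $u\to\bot\leftarrow u+b\sim v+b\leftarrow v$.
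- Suppose $b$ points inward. Since $u$ is not a solution, it has a good move $a$ that is outward or parallel to the boundary. As $a\ne-b$, it is parallel. Use the second chain in (7), with its first link replaced by $u\to\bot\leftarrow u+a$.

In each case, (6) shows that the points used are states and that the claims used are smaller.

*(iii) $\bot_0\sim j\gamma e$ for $0\le j\le1/\gamma$, ranked by $j$.* The origin is settled with side $0$, so the case $j=0$ is a step. For larger $j$, use the previous claim and (ii).

The point $e$ is settled with side $1$, so the final claim has the chain $\bot_0\sim e\to\bot_1$. ∎

## Appendix B. Hardness of TWO-SINKS: Proof of Lemma 2

Fix a problem in FREGE, its algorithm and an input. We may assume that the algorithm makes exactly $m\ge1$ queries, each with at most $s$ gates, where $m$ and $s$ are polynomial. It ignores the answers to padding queries and to repeated queries.

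We obtain a complete binary tree whose inner node $\tau\in\{0,1\}^{<m}$ carries a polynomial-time computable formula $\varphi_\tau$. Number the leaves $0,\dots,2^m-1$. The output at a leaf gives it one of three types.

- **Type 0.** The output is a solution.
- **Type 1.** At an ancestor $\nu$, a formula without quantifiers received the wrong answer.
- **Type 2.** There are ancestors $\nu,\nu_0,\nu_1$ with $\varphi_\nu=Qx\,\psi$ and $\varphi_{\nu_b}=\psi|_b$ whose answers violate (5). These nodes are distinct, because their formulas are.

### B.1 Evaluating Formulas Step by Step

All formulas below have at most $s$ gates. Let $\mathcal E_0$ consist of the two bits and the formulas without quantifiers. Let $\mathcal E_{k+1}$ consist of $\mathcal E_k$, the formulas with $k+1$ quantifiers, and the terms $(u\circ v)$ such that $\circ\in\{\wedge,\vee\}$, $u,v\in\mathcal E_k$, and either $u$ is a bit or $v$ is a formula. The last condition keeps lengths polynomial. An *expression* is an element of $\mathcal E_s$.

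For an expression that is not a bit, define $\mathrm{next}$ as follows.

- A formula without quantifiers becomes its value.
- $Qx\,\psi$ becomes $(\psi|_0\circ\psi|_1)$, where $\circ$ is the connective of $Q$ in (5).
- In $(u\circ v)$, apply $\mathrm{next}$ to the first operand that is not a bit. If both are bits, the term becomes its value.

This operation preserves each $\mathcal E_k$. Put $T=0$ on bits, $T=3\cdot2^k-2$ on formulas with $k$ quantifiers, and $T(u\circ v)=T(u)+T(v)+1$. Then $\mathrm{next}$ decreases $T$ by one.

### B.2 The States

A *labeling* $\rho$ assigns an expression to every inner node, with $\rho(\tau)=\varphi_\tau$ for all but at most three nodes. It is described by listing the exceptions. Let $\rho_0$ be the labeling without exceptions.

A *position* is a pair $\pi=(\tau,u)$ of an inner node and an expression. Its rank is $(m-|\tau|,T(u))$. Besides the sinks, the states are the triples $[\ell,\rho,\pi]$ with $0\le\ell\le2^m$, ranked by $\pi$.

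A step keeps $\ell$ and $\rho$ and acts on $\pi=(\tau,u)$ as follows.

- If $u$ is not a bit, go to $(\tau,\mathrm{next}(u))$.
- If $u$ is a bit and the child $\tau u$ is an inner node, go to $(\tau u,\rho(\tau u))$.
- If $u$ is a bit and $\tau u$ is a leaf, go to $\bot_1$ if its number is less than $\ell$, and to $\bot_0$ otherwise.

Let $R(\ell,\rho)$ be the state with position $(\mathrm{root},\rho(\mathrm{root}))$.

### B.3 The Claims

There are five families, each ranked above the previous one. The first three are ranked internally by $\pi$.

**(A) Extreme thresholds.** We claim $[0,\rho_0,\pi]\sim\bot_0$ and $[2^m,\rho_0,\pi]\sim\bot_1$. One step leads to the stated sink or to a state covered by a smaller claim of this family.

**(B) Advancing one label.** Suppose the labeling $\rho'$ arises from $\rho$ by applying $\mathrm{next}$ at one node $\nu$. We claim $[\ell,\rho,\pi]\sim[\ell,\rho',\pi]$.

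Take a step on both sides. The results are the same sink or have the same position, unless the step enters $\nu$. In that case the positions are $(\nu,\rho(\nu))$ and $(\nu,\rho'(\nu))$, and one more step on the left makes them equal. If no sink was reached, a smaller claim of this family completes the chain.

In particular, a claim of this family joins $R(\ell,\rho)$ to $R(\ell,\rho')$, preceded by one step if $\nu$ is the root.

**(C) Unreachable leaves.** Say that $\rho$ *blocks* leaf $\ell$ at its ancestor $\nu$ if $\rho(\nu)$ is the bit that leads away from $\ell$. Call a position $(\tau,u)$ *safe* if $\tau$ is not an ancestor of $\ell$, or $\tau$ is a proper ancestor of $\nu$, or $(\tau,u)=(\nu,\rho(\nu))$. For safe $\pi$ we claim $[\ell,\rho,\pi]\sim[\ell+1,\rho,\pi]$.

Take a step on both sides. If the step reaches a leaf, that leaf is not $\ell$, so both sides go to the same sink. Otherwise both sides reach the same safe position, and we use a smaller claim. The position of $R(\ell,\rho)$ is safe, so this family includes $R(\ell,\rho)\sim R(\ell+1,\rho)$.

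**(D) Moving the threshold.** For every leaf $\ell$ we claim

$$R(\ell,\rho)\sim R(\ell+1,\rho) \tag{8}$$

with $\rho=\rho_0$. If $\ell$ has type 2, we also claim (8) for every *synchronized* $\rho$. This means that $\rho$ agrees with $\rho_0$ outside $\nu,\nu_0,\nu_1$ and that $\rho(\nu)=(\rho(\nu_0)\circ\rho(\nu_1))$, where $\circ$ is the connective of $Q$.

For type 0 the chain is a single step, which may be unsound. For the other types, the claim has rank $T(\rho(\nu))$, and we define $\rho^+$ as follows.

- For type 1, apply $\mathrm{next}$ at $\nu$. Then $\rho^+$ blocks $\ell$.
- For type 2 with $\rho=\rho_0$, apply $\mathrm{next}$ at $\nu$. Then $\rho^+$ is synchronized.
- Suppose $\rho$ is synchronized and $\rho(\nu_0),\rho(\nu_1)$ are not both bits. Apply $\mathrm{next}$ to the first of them that is not a bit, and also at $\nu$. Then $\rho^+$ is synchronized.
- Suppose $\rho$ is synchronized and both are bits. Apply $\mathrm{next}$ at $\nu$. The three labels are now bits that obey (5), whereas the three answers on the path to $\ell$ do not. So $\rho^+$ blocks $\ell$.

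The chain goes from $R(\ell,\rho)$ to $R(\ell,\rho^+)$ by (B). It continues to $R(\ell+1,\rho^+)$ by (C) or by a smaller claim of family (D). It ends at $R(\ell+1,\rho)$ by (B).

**(E) Sweeping the leaves.** We claim $\bot_0\sim R(\ell,\rho_0)$, ranked by $\ell$. For $\ell=0$ use (A). For larger $\ell$ use the previous claim and (D).

The final claim has the chain $\bot_0\sim R(2^m,\rho_0)\sim\bot_1$, by (E) and (A).

All chains have constant length and are computable in polynomial time. The only claims that can be broken are those of the form (8) at a leaf of type 0. Such a leaf gives a solution. ∎

## Appendix C. Constructing the Smooth Function: Proof of Lemma 3

### C.1 Interpolation from a Grid

Two points $p,q\in\mathbb Z^n$ are *neighbors* if $q-p=\pm e_i$ for some $i$. We then write $p\prec q$ if $p_i$ is even. One may picture $q$ as a cube that extends in its odd coordinates, and $p$ as a facet of it. Let $\omega(p)$ be the number of odd coordinates of $p$, and let $\omega_J(p)$ count only those outside a set $J$ of coordinates.

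A map $h$ from $Y\subseteq\mathbb Z^n$ to a linearly ordered set is *admissible* if two conditions hold:

- $h(p)\le h(q)$ whenever $p\prec q$ in $Y$;
- each point has at most one neighbor in $Y$ with the same value, called its *partner*.

A point without a partner is *single*.

Let $\theta(t)=3t^2-2t^3$. Put $\beta(t)=\theta(1-|t|)$ for $|t|\le1$, and $\beta(t)=0$ otherwise. For $h:\mathbb Z^n\to\mathbb Z$ define

$$f_0(x)=\sum_{p\in\mathbb Z^n}h(p)\prod_{j=1}^n\beta(x_j-p_j).$$

Since $\theta(t)+\theta(1-t)=1$, this is a convex combination of the values $h(p)$ with $\|x-p\|_\infty<1$.

**Lemma 4.** *Fix $n$. Let $h:\mathbb Z^n\to\mathbb Z$ be admissible, with values at neighbors differing by at most $H\ge1$. There are a function $f=f_0+r$ and a rational $\varepsilon_0=\Theta(1/H)$, $\varepsilon_0<1$, with these properties.*

1. *$f$ is $O(H)$-Lipschitz and $O(H)$-smooth, and $|r|,\|\nabla r\|\le1/10$.*
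2. *$f$ and $\nabla f$ can be evaluated exactly in polynomial time from $O(1)$ values of $h$.*
3. *If $\|\nabla f(x)\|\le\varepsilon_0$, then every grid point nearest to $x$ is single.*

*Proof.* On a unit cube the values of $h$ differ by at most $nH$. So $f_0$ is $L_0$-Lipschitz and $L_0$-smooth for some integer $L_0=\Theta(H)$.

Let $\zeta(t)$ equal $1$ for $t\le1/8$, equal $\theta(2-8t)$ on $[1/8,1/4]$, and vanish for $t\ge1/4$. For partners $p\prec q$, let $I=I_1\times\dots\times I_n$ be the segment between them, and set

$$r_I(x)=-\langle x-p,q-p\rangle\prod_j\zeta(\operatorname{dist}(x_j,I_j)).$$

Distinct pairs give disjoint grid edges, which are at $\ell_\infty$-distance at least $1$. So the functions $r_I$ have disjoint supports. Put $r=\eta\sum_Ir_I$, where the rational constant $\eta>0$ is small enough that $\eta$, $|r|$ and $\|\nabla r\|$ are all at most $2^{-n}/20$. Properties 1 and 2 follow. Let $\varepsilon_0=\eta/(3n2^nL_0)$.

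Let $u$ be a grid point nearest to $x$, and put $\delta_j=|x_j-u_j|\le1/2$. Call $j$ *exceptional* if $\delta_j>0$ and $u+\operatorname{sign}(x_j-u_j)e_j$ is the partner of $u$. For every other $j$ we have

$$|\partial_jf_0(x)|\ge2^{-n}\delta_j. \tag{9}$$

Indeed, for $\delta_j>0$ the derivative is $\theta'(\delta_j)\ge3\delta_j$ times a convex combination of the differences of $h$ along the $j$-edges of a unit cube containing $x$. By admissibility, no two of these differences have opposite signs. The edge at $u$ has weight at least $2^{1-n}$ and a nonzero integer difference. This gives (9).

Now suppose that $\|\nabla f(x)\|\le\varepsilon_0$ and that $u$ belongs to a pair $p\prec q$ with $e=q-p=\pm e_i$. Then $\|\nabla f_0(x)\|\le2^{-n}/10$. By (9), $x$ is within $\ell_\infty$-distance $1/10$ of the segment $[p,q]$. Hence

$$\nabla f(x)=\nabla f_0(x)-\eta e.$$

Applying (9) again gives $\delta_j\le2^n\varepsilon_0$ for all $j\ne i$.

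Let $x'$ be the projection of $x$ onto the line through $p$ and $q$. Since $h(p-e)\ge h(p)=h(q)\ge h(q+e)$, we have $\langle\nabla f_0(x'),e\rangle\le0$. Therefore

$$\langle\nabla f(x),e\rangle\le L_0\,n2^n\varepsilon_0-\eta=-\tfrac23\eta<-\varepsilon_0,$$

a contradiction. ∎

The next lemma pairs off the complement of a box. Let $Q=\prod_jI_j\subseteq\mathbb Z^n$, where each $I_j$ is $\mathbb Z$, an interval with even endpoints, or an interval with odd endpoints. Define

$$\Lambda_Q(p)=\sum_j\pm\left\lceil\operatorname{dist}(p_j,I_j)/2\right\rceil,$$

with the minus sign exactly for the intervals with odd endpoints. For $p\notin Q$, let $i(p)$ be the first index with $p_i\notin I_i$, and put $g_Q(p)=(\Lambda_Q(p),\omega_{\{i(p)\}}(p))$.

**Lemma 5.** *The map $g_Q$ is admissible on $\mathbb Z^n\setminus Q$ and has no single points. Partners differ in coordinate $i(p)$, where their distances from the interval are $2k-1$ and $2k$ for some $k\ge1$. If $p\prec q$ differ in coordinate $j$ and exactly one of $p_j,q_j$ lies in $I_j$, then $\Lambda_Q(p)<\Lambda_Q(q)$.*

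*Proof.* For either parity of the endpoints, the $j$th summand of $\Lambda_Q$ is nondecreasing along $\prec$. It is constant on $I_j$ and changes strictly across the boundary of $I_j$. Outside $I_j$, it agrees on two neighbors exactly when their distances are $2k-1$ and $2k$.

So if $p\prec q$ lie outside $Q$ and $\Lambda_Q(p)=\Lambda_Q(q)$, then $i(p)=i(q)$. The second entry of $g_Q$ then stays the same if they differ in that coordinate, and increases by one otherwise. ∎

### C.2 The Periodic Structure

Intervals in Sections C.2 and C.3 are sets of integers. For a positive integer $V$ define the following subsets of $\mathbb Z^6$:

$$X=[-1,2V+1]\times[0,2]\times\big([0,2V]\times[0,2]\big)^2,\qquad E=[-1,2V+1]\times\{o\},$$

where $o=(0,0,0,2V,2)$. A set $Y\subseteq X$ is *closed* if $p\in X$, $q\in Y$ and $p\prec q$ imply $p\in Y$. The set $E$ is closed. The instance of TWO-SINKS enters only through the next lemma, which we prove in Section C.3.

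**Lemma 6.** *An instance of TWO-SINKS determines an integer $V$, a closed set $K$ with $E\subseteq K\subseteq X$, and an admissible map $g_K:K\to[0,V+6]^3$. The number $V$, membership in $K$ and the map $g_K$ are computable in polynomial time. From any single point one can compute a broken claim.*

Let $g_E$ be the restriction of $g_{\mathbb Z\times\{o\}}$ to $X\setminus E$. The last five intervals of $X$ have even endpoints, so the partners given by Lemma 5 stay in $X\setminus E$. Thus $g_E$ is admissible and has no single points.

Divide the points $(p,z)\in X\times\mathbb Z$ into six blocks, according to $p$ and the residue of $z$ modulo 4.

| | $z\equiv0$ | $z\equiv1$ | $z\equiv2$ | $z\equiv3$ |
|---|:-:|:-:|:-:|:-:|
| $p\in E$ | 1 | 4 | 2 | 2 |
| $p\in K\setminus E$ | 1 | 4 | 3 | 6 |
| $p\in X\setminus K$ | 5 | 5 | 3 | 6 |

Block 1 is the valley copy of $K$, and block 4 is the ridge copy. Let $g(p,z)$ be the block number followed by

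- $g_K(p)$ in blocks 1 and 4,
- $g_E(p)$ in blocks 3 and 6,
- $\omega(p)$ in blocks 2 and 5.

Block numbers are nondecreasing along $\prec$. For a change in $p$, this holds because $E$ and $K$ are closed and each column is nondecreasing downward. For a change in $z$, it holds because each entry of an odd column is at least its two cyclic neighbors in the same row.

Within blocks 1, 3, 4 and 6, neighbors have the same $z$, so partners are those of $g_K$ or $g_E$. Within blocks 2 and 5, a change in $p$ changes $\omega$ strictly, and each point has exactly one neighbor in the $z$-direction, which is its partner. Hence $g$ is admissible, and its single points come from single points of $K$.

Pad the values of $g$ with zeros to length four and read them as numbers in base $2V+7$. They then lie in $[0,W-1]$, where $W=(2V+7)^4$. With $Q=X\times\mathbb Z$, define on $\mathbb Z^7$

$$h(q)=\begin{cases}g(q)&q\in Q,\\ W\Lambda_Q(q)+\omega_{\{i(q)\}}(q)&q\notin Q.\end{cases}$$

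In both cases $0\le h-W\Lambda_Q<W$. Lemma 5 now gives the following properties.

- **(H1)** $h$ is admissible, and every single point yields a broken claim. Values at neighbors differ by at most $2W$.
- **(H2)** $h(q)\ge0$ if $-1\le q_1\le2V+1$, and $h(q)\ge-W$ if $-2\le q_1\le2V+2$.
- **(H3)** $h(-2e_1)=h((2V+2)e_1)=-W$.
- **(H4)** $h$ increases by at least $1$ when $q_1$ changes from $-2$ to $-1$, or from $2V+2$ to $2V+1$.

### C.3 The Set $K$: Proof of Lemma 6

**A three-colored complex.** Take the states as vertices of color 1. For each state $v$ that is not a sink, add vertices $v^2$ and $v^3$. For each claim $c$, add vertices $c^2$ and $c^3$. Superscripts denote colors. The two copies of a broken claim are called *broken* vertices.

Order the vertices with the sinks first, then the triples $v^2<v<v^3$ in the order of the states, and then the pairs $c^2<c^3$ in the order of the claims. Number them $0,\dots,V$ in this order. The last vertex $V$ is the copy of claim $M$ with color 3.

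Each vertex other than a sink gets a list:

$$\operatorname{list}(v^2)=(S(v)),\qquad \operatorname{list}(v)=(v^2),\qquad \operatorname{list}(v^3)=(v,v^2,S(v)).$$

If $c$ is broken, $\operatorname{list}(c^i)$ consists of its one or two ends. Otherwise, cut loops out of the chain of $c$ until its states are distinct. With $\{i,j\}=\{2,3\}$, replace each step between $v$ and $S(v)$ by $v^j$, and each link to a claim $b$ by $b^j$. The result is $\operatorname{list}(c^i)$. Its links are distinct, since each determines the pair of states that it joins.

The lists have three properties.

1. The entries of $\operatorname{list}(w)$ are distinct, smaller than $w$, and different in color from $w$. The list is nonempty.
2. If $w$ is not broken, then of any two consecutive entries of $\operatorname{list}(w)$, one belongs to the list of the other. Here we use that the list of a copy of a claim always contains its ends.
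3. $\operatorname{list}(V)$ contains both sinks.

Let $\Delta$ consist of all singletons and, for each $w$ with list $(w_1,\dots,w_k)$, the sets $\{w,w_j\}$. If $w$ is not broken, include also the sets $\{w,w_{j-1},w_j\}$. By properties 1 and 2, $\Delta$ is closed under taking nonempty subsets, and each of its members has distinct colors.

**Drawing the complex.** View $\mathbb Z^6$ as a product of three planes, one for each color. In each plane draw a *comb* with *spine* $[0,2V]\times\{0\}$. A vertex $w\ge2$ adds to the comb of its color the *tooth* $(2w,1)$ and the *tip* $(2w,2)$. The sinks $0$ and $1$ add to the first comb the teeth $(-1,0)$ and $(2V+1,0)$, and have no tips. The *foot* of a vertex is the point of the spine adjacent to its tooth.

The *support* of a point in the product of the three combs is the set of vertices whose tooth or tip it uses. Let $K$ be the set of such points that use at least one tip and whose support lies in $\Delta$.

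Passing from $q\in K$ to a point $p\prec q$ of $X$ does one of three things: it moves along a spine, changes a tooth to its tip, or changes a tooth to its foot. Tips are kept and the support does not grow, so $K$ is closed. Each point of $E$ uses the tip of $V$ and has support $\{V\}$, $\{0,V\}$ or $\{1,V\}$. So $E\subseteq K$ by property 3.

**The map $g_K$.** For $p\in K$, let $w$ be the largest vertex of its support. Since $p$ uses a tip, $w$ is not a sink. Let its list be $(w_1,\dots,w_k)$.

Put $j=0$ if $p$ uses the tip of a vertex other than $w$. Otherwise the tip of $w$ is its only tip. In that case let $j$ be the largest index with $w_j$ in the support, or $j=1$ if there is none. We call $(w,j)$ the *class* of $p$.

The class does not increase when we pass from $q$ to $p\prec q$. Indeed, the support does not grow, so $w$ cannot increase. If $w$ stays the same, then $j=0$ is preserved because tips are kept, and a positive $j$ can only decrease.

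We put $g_K=(w,j,\mu)$. It remains to define an admissible map $\mu$ on each class.

- *Case $j=0$.* Let $J$ be the two coordinates of the plane of $w$, and put $\mu=\omega_J$. Exchanging the tooth and the tip of $w$ stays in the class and gives the unique partner.

- *Case $j=1$, or $j\ge2$ with $w$ not broken.* Let $u=w_1$ if $j=1$, and $u=w_{j-1}$ otherwise. The supports in the class are $\{w\}$ and $\{w,u\}$ in the first case, and $\{w,w_j\}$ and $\{w,w_j,u\}$ in the second. So the class is a product, and its factor in the plane $J$ of $u$ is the spine together with the tooth of $u$.

  On this factor let $\phi=0$ at the tooth, and let $\phi=\lceil t/2\rceil$ at a spine point at distance $t$ from the foot of $u$. The foot and the ends of the spine have even coordinates. Hence $\phi$ is admissible: it pairs the tooth with the foot, and the remaining spine points with each other. Put $\mu=\phi+\omega_J$. Every point of the class then has exactly one partner.

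- *Case $j=2$ with $w$ broken.* Put $\mu=\omega$.

Single points occur only in the last case, where $w$ identifies a broken claim. Everything is computable from the list of $w$ and the test of whether $w$ is broken, and both take polynomial time. This proves Lemma 6. ∎

### C.4 Proof of Lemma 3

Apply Lemma 4 to $h$ with $n=7$ and $H=2W$, obtaining $f$ and $\varepsilon_0$. By (H1), any point with $\|\nabla f\|\le\varepsilon_0$ yields a broken claim.

**MOUNTAIN-PASS.** Take $\varepsilon=\varepsilon_0$ and

$$F(x)=2+f\big(-2e_1+(2V+4)x\big),\qquad\Omega=\{x:x_1<1/2\}.$$

By (H3), $F(0)$ and $F(e_1)$ are at most $2.1-W<0$. On $\partial\Omega$ the first argument of $f$ equals $V$, so (H2) gives $F\ge1$. Since $\nabla F=(2V+4)\nabla f$ at corresponding points, every $\varepsilon$-stationary point of $F$ yields a broken claim, whatever its value.

**MIN-MAX.** Take $\varepsilon=\varepsilon_0/2$ and, for $x\in\mathbb R^6$ and $y\in[0,1]$,

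$$G(x,y)=W+1+f\big(-\tfrac32+(2V+3)y,\ x\big).$$

By (H2), $G\ge0$. By (H4) and $\theta'(1/2)=3/2$, we have $\partial_yG>1$ at $y=0$ and $\partial_yG<-1$ at $y=1$. So every solution has $0<y<1$. There $\|\nabla f\|\le\|\nabla G\|\le\varepsilon_0$, and we again obtain a broken claim.

Both functions satisfy (4) with $L=O(V^2W)$ and can be evaluated in polynomial time. The numbers $V$, $W$, $L$ and $\varepsilon$ have polynomially many bits. This proves Lemma 3. Larger dimensions follow by adding variables on which the function does not depend. ∎
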